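\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dt}{dt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}

\begin{document}

\title[Polynomial projections and dimensionality type]{Polynomial projections of bounded degree do not compute Zariski's dimensionality type}
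\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
O. Zariski defined the dimensionality type of a hypersurface singularity using the discriminants of generic formal projections. He showed that for each singularity one may use polynomial projections of sufficiently high degree instead. It has been asked whether this degree can be bounded, and even whether degree one always suffices. In this paper, we show that no fixed degree suffices. For every $N$, we construct a complex algebraic hypersurface for which generic projections of degree $N$ give the wrong dimensionality type, and give an answer which depends upon the choice of local coordinates.

The examples have dimension $O(N^2\log^2(N+1))$. Thus, a degree which is adequate for all singularities of dimensionality type at most $\sigma$ is at least a constant multiple of $\sqrt\sigma/\log\sigma$.
\end{abstract}

\maketitle

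\section{Introduction}

Zariski's theory of equisingularity \cite{Z2} rests upon one integer, the dimensionality type $\dt(W)$ of a hypersurface singularity $W\subset(k^n,0)$. One projects $W$ generically to $(k^{n-1},0)$, replaces $W$ by the reduced discriminant of this projection, and repeats. Then $\dt(W)$ is the number of steps needed to reach a smooth hypersurface. By work of Zariski and H. Hironaka \cite{Hir}, the level sets of this function stratify any algebraic hypersurface (see also \cite{Lip}). The difficulty in using this canonical stratification lies in the word ``generic''. The components of Zariski's projection are power series, each of whose infinitely many coefficients is an indeterminate.

For a given $W$, Zariski showed that polynomial projections of sufficiently high degree can be used \cite[Prop 5.3]{Z2}, but he gave no estimate for this degree. For dimensionality type 1, any transverse projection will do \cite{Z1}. I. Luengo \cite{Lu} showed that transversality is not enough for type 2. Nevertheless, generic linear projections suffice for type 2. This was proved by J. Brian\c con and J. P. Henry \cite{BH} for families of isolated surface singularities and by A. Parusi\'nski and L. P\u aunescu \cite{PP} in general. The introduction to Parusi\'nski's survey \cite{Par} records as open the question of whether the necessary degree can be bounded. In \cite[\S1, \S2.1]{PP}, the authors ask whether degree one is always sufficient, and whether the notion defined by linear projections is preserved by non-linear changes of coordinates.

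Theorem \ref{thm:main} shows that there is no bound valid for all singularities. For each $N\geq1$, we exhibit a hypersurface $V\subset(k^n,0)$ of dimensionality type $n-2$ to which generic projections of degree $N$ assign the value $n-1$. This happens even if only the first projection is required to have degree $N$. Moreover, a change of local coordinates changes the value assigned by projections of degree $N$. The case $N=1$ answers both of these questions of \cite{PP} in the negative. Corollary \ref{cor:growth} gives a lower bound for the necessary degree in terms of the dimensionality type.

The relevant feature of a projection $\pi$ of degree $N$ is elementary. Let $\nu(P)$ be the vector of values at a point $P$ of the monomials of degree at most $N$. As $(P,P')$ ranges over pairs of points in a common fiber of $\pi$, the vectors $\nu(P)-\nu(P')$ lie in a proper subspace, so that certain determinants vanish. Our strategy is to make the iterated discriminants of $V$ evaluate these determinants. Their size is polynomial in $n$, whereas fewer than $n$ discriminants are at our disposal. Thus, the evaluation must proceed in parallel.

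In Section \ref{sec:dt}, we recall the definitions. We then give one method of producing components of discriminants and one method of bounding the dimensionality type from above. In Section \ref{sec:arith}, we show that three successive discriminants can carry out arbitrarily many simultaneous additions and multiplications. The idea of encoding arithmetic in incidences goes back to von Staudt and underlies Mn\"ev's universality theorem \cite{Mn}. In our situation, the directions of projection are generic and cannot be chosen. We overcome this by using mutually tangent hypersurfaces, on which a generic projection acts to first approximation as a coordinate projection.

In Section \ref{sec:iota}, we use $2m+1$ discriminants to collect data from $2^m$ points. The data are recorded as cross-ratios in pencils of hypersurfaces, as in H. Whitney's example of continuous moduli \cite[Ex 13.1]{Wh}. In Section \ref{sec:main}, we combine these constructions with S. Berkowitz's parallel algorithm for determinants \cite{Ber}.

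We do not address upper bounds for the degree which are allowed to depend upon the dimension. Nor do we decide whether projections of bounded degree can underestimate the dimensionality type (see Question \ref{ques:under}).

Throughout this paper, all fields have characteristic 0. We fix an algebraically closed field $k$ containing an element $\tau$ transcendental over $\bQ$; for example, $k=\bC$.

\section{$\dt_N(W)$ for a hypersurface $W$}
\label{sec:dt}

We begin by recalling Zariski's definition, together with its variants for projections of bounded degree.

A \emph{hypersurface} in $X=\Spec K[[x_1,\ldots,x_n]]$ is a subscheme $W=\{f=0\}$ with $f$ non-zero and square-free. We allow $f$ to be a unit, in which case $W$ is empty. A \emph{projection} $\pi:X\to X'$ is given by series $\xi_1,\ldots,\xi_{n-1}$ without constant term whose linear parts are independent. Complete these to coordinates $\xi_1,\ldots,\xi_{n-1},\zeta$ on $X$. If $f$ does not vanish identically on the fiber $\{\xi=0\}$, then $f$ is a unit times a Weierstrass polynomial in $\zeta$. The square-free part of the discriminant of this polynomial defines a hypersurface $\Delta_\pi(W)\subset X'$. The discriminant of a monic polynomial of degree 0 or 1 is taken to be 1.

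These constructions commute with extension of $K$. We shall extend scalars without change of notation.

\begin{defn}
\label{defn:generic}
For $1\leq N\leq\infty$, the \emph{generic projection of degree $N$} is
$$\xi_i\ =\ \sum_{1\leq|\nu|\leq N}u_{i,\nu}\,x^\nu,\qquad 1\leq i\leq n-1,$$
defined over the field $K(u)$ obtained by adjoining indeterminates $u_{i,\nu}$. A \emph{generic tower} is a sequence
$$X=X_0\xrightarrow{\pi_1}X_1\xrightarrow{\pi_2}\cdots\xrightarrow{\pi_{n-1}}X_{n-1}$$
of generic projections of arbitrary degrees, each having its own new indeterminates. For a hypersurface $W\subset X$, we set $W_0=W$ and $W_j=\Delta_{\pi_j}(W_{j-1})$.
\end{defn}

The kernel of the differential of a generic projection lies in no proper cone defined over $K$. Consequently, the discriminants $W_j$ are defined. For the same reason, a generic projection maps each smooth hypersurface defined over $K$ isomorphically onto its target.

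\begin{defn}
\label{defn:dt}
Let $W$ be a non-empty hypersurface in $X$. We denote the largest $j\leq n-1$ for which $W_j$ is non-empty by
\begin{enumerate}
\item $\dt(W)$, if each $\pi_i$ has degree $\infty$;
\item $\dt_N(W)$, if each $\pi_i$ has degree $N$;
\item $\dt'_N(W)$, if $\pi_1$ has degree $N$ and the other $\pi_i$ have degree $\infty$.
\end{enumerate}
If $W$ is empty, each of these is defined to be $-1$.
\end{defn}

Thus, $\dt(W)$ is Zariski's dimensionality type (see \cite[\S2]{PP}). For non-empty $W$, we have $\dt'_N(W)=1+\dt(\Delta_{\pi_1}(W))$. If the plane curve $W_{n-2}$ is singular, then its Weierstrass polynomial has degree at least 2, so that $W_{n-1}$ is non-empty.

We shall never compute all of $W_j$, only some of its components. We say that a non-zero series $F$ is \emph{supported on} $W=\{f=0\}$ if $F$ divides a power of $f$.

\begin{prop}
\label{prop:restrict}
Let $H$ be a smooth component of $W$ and let $\pi:X\to X'$ be a generic projection. Let $s:X'\to X$ be the section of $\pi$ with image $H$. If $F$ is supported on $W$ and $s^*F\neq0$, then $s^*F$ is supported on $\Delta_\pi(W)$.
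\end{prop}

\begin{proof}
Write the Weierstrass polynomial of $W$ as $(\zeta-g)f_1$, where $H=\{\zeta=g(\xi)\}$. Since $s^*F\neq0$, the series $F$ is prime to $\zeta-g$ and therefore divides a power of $f_1$. Hence, $s^*F$ divides a power of $f_1(\xi,g)$. The assertion follows from the identity
$$\disc((\zeta-g)f_1)\ =\ \disc(f_1)\cdot f_1(\xi,g)^2.\qedhere$$
\end{proof}

\begin{cor}
\label{cor:restrict}
Let $\alpha,\beta$ be series supported on $W$ which vanish at the origin and have independent differentials there. For any generic tower, $\pi_2\pi_1$ has a section $s:X_2\to X$ with image $\{\alpha=\beta=0\}$. If $F$ is supported on $W$ and $s^*F\neq0$, then $s^*F$ is supported on $W_2$.
\end{cor}

\begin{proof}
Let $s_1$ be the section of $\pi_1$ with image $\{\alpha=0\}$. By Proposition \ref{prop:restrict}, $s_1^*\beta$ defines a smooth component of $W_1$. Let $s_2$ be the section of $\pi_2$ with this image. Set $s=s_1s_2$ and apply Proposition \ref{prop:restrict} twice.
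\end{proof}

The next proposition provides our upper bounds. It is a form of Zariski's principle that a hypersurface is equisingular along a subvariety at a general point of that subvariety. We give a direct proof which also applies to projections of finite degree. If $\delta$ is a derivation of the field $K$, we let $\delta$ act on $K[[x]]$ through the coefficients.

\begin{prop}
\label{prop:derivation}
Let $W$ be defined by the square-free part of a non-zero series $f\in K[[x_1,\ldots,x_n]]$. Suppose that $Df\in(f)$ for some derivation
$$D\ =\ \delta+\sum_j v_j\frac{\partial}{\partial x_j},\qquad v_j\in K[[x]],\quad (v_1(0),\ldots,v_n(0))\neq0.$$
Then $\dt(W)\leq n-2$. If each $v_j$ lies in $K$, then also $\dt_N(W)\leq n-2$ for every $N$.
\end{prop}

\begin{proof}
Suppose that $f=g^eg'$, with $g$ prime and not dividing $g'$. Since $g^e$ divides $Df$, we see that $g$ divides $e\,g'Dg$ and thus divides $Dg$ (cf. \cite{Sei}). We may therefore assume that $f$ is square-free.

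We argue by induction on $n$. If $n=1$, then $Dx_1$ is a unit. Thus, $D$ does not preserve $(x_1)$ and $W$ is empty.

Let $n\geq2$ and let $\pi$ be the generic projection of degree $N$, where either $N=\infty$ or the $v_j$ are constant. In both cases, we can write
$$\sum_jv_j\frac{\partial\xi_i}{\partial x_j}\ =\ \sum_{0\leq|\nu|\leq N}e_{i,\nu}\,x^\nu,\qquad e_{i,\nu}\in K[u].$$
Here $e_{i,0}\neq0$, because some $v_j(0)$ is non-zero. Extend $\delta$ to $K(u)$ by setting $\delta(u_{i,\nu})=-e_{i,\nu}$. Then $D\xi_i=e_{i,0}$. Since $D$ is continuous, it preserves the subring $A=K(u)[[\xi]]$. Its restriction to $A$ is $\delta+\sum_ie_{i,0}\,\partial/\partial\xi_i$, where $\delta$ now acts on the coefficients of series in $\xi$.

The derivation $D$ also acts on the finite free $A$-algebra $B=K(u)[[x]]/(f)$. Choose a basis $\{b_i\}$ of $B$ and write $Db_i=\sum_jQ_{ij}b_j$. For $b\in B$, the matrix of multiplication by $Db$ differs by a commutator from the derivative of the matrix of multiplication by $b$. Hence, $\Tr(Db)=D\Tr(b)$. The matrix $G=(\Tr(b_ib_j))$ therefore satisfies $DG=QG+GQ^t$, so that
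$$D(\det G)\ =\ 2\Tr(Q)\det G.$$
Since $\det G$ is the discriminant up to a unit, the inductive hypothesis applies to $\Delta_\pi(W)$.
\end{proof}

\section{Arithmetic in iterated discriminants}
\label{sec:arith}

In this section, we show that discriminants of generic projections can imitate the elimination of variables from linear forms. We then use elimination to add and multiply the coefficients of these forms.

\begin{notation}
\label{note:E}
Set $R=K[[t,x]]$. For $i\geq0$, set $E_i=\Spec R[[w,y_1,\ldots,y_i]]$. With the convention $y_0=1$, consider the ideals
$$\fn_i=(w,y_1,\ldots,y_i),\qquad \fb_i=(y_i,\ wy_{i-1},\ \ldots,\ w^{i-1}y_1,\ w^iy_0).$$
To a linear form $A=\sum_{j=0}^ia_jY_j$ with coefficients in $R$, we associate
$$[A]_i\ =\ \sum_{j=0}^ia_j\,w^{i-j}y_j\ \in\ \fb_i.$$
The displayed generators of $\fb_i$ are its minimal monomial generators, so they form a basis of the $R$-module $\fb_i/\fn_i\fb_i$. In particular, $[A]_i\notin\fn_i\fb_i$ if $A\neq0$.

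For $i\geq1$, a generic projection of $E_i$ maps $\{y_i=0\}$ isomorphically onto its target. We use this isomorphism to identify the target with $E_{i-1}$. Similarly, we use $\{w=0\}$ to identify the target of a generic projection of $E_0$ with $\Spec R$. These projections may be generic with respect to any coordinates.
\end{notation}

\begin{defn}
\label{defn:occurs}
A non-zero linear form $A$ \emph{occurs in} the hypersurface $W\subset E_i$ if some series congruent to $[A]_i$ modulo $\fn_i\fb_i$ is supported on $W$. We call a non-zero form \emph{elementary} if all of its coefficients lie in $\{0,1,-1\}$.
\end{defn}

If $A$ occurs in $W$, then so does the product of $A$ with any unit of $R$.

\begin{prop}
\label{prop:eliminate}
Let $i\geq1$, and let $A,B$ be forms occurring in $W\subset E_i$ whose coefficients of $Y_i$ are $1$ and $b$, respectively. Assume that $B-bA\neq0$. Then, for a generic projection $\pi$, the form $B-bA$ occurs in $\Delta_\pi(W)\subset E_{i-1}$. Moreover, $w$ is supported on $\Delta_\pi(W)$.
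\end{prop}

\begin{proof}
Let $F_A,F_B$ be series as in Definition \ref{defn:occurs}. Since $\fb_i=(y_i)+w\fb_{i-1}\cO(E_i)$, we can write $F_A=\epsilon y_i-g_0$ with $\epsilon$ a unit and $g_0\in w\fb_{i-1}\cO(E_i)$. Thus, $H=\{F_A=0\}$ is a smooth component of $W$ with coordinate ring
$$S\ =\ R[[w,y_1,\ldots,y_{i-1}]].$$
The restriction of $y_i$ to $H$ lies in $w\fb_{i-1}$. Consequently, $\fb_i$ and $\fn_i$ restrict on $H$ to $w\fb_{i-1}$ and $\fn_{i-1}$. Since $[B-bA]_i=w[B-bA]_{i-1}$, we conclude that
$$F_B|_H\ =\ (F_B-bF_A)|_H\ =\ wG,\qquad G\equiv[B-bA]_{i-1}\pmod{\fn_{i-1}\fb_{i-1}}.$$
In particular, $G\neq0$.

The isomorphism $\pi|_H:H\to E_{i-1}$ is given by an automorphism $\theta$ of $S$. By our identification of the target of $\pi$, we have $\pi^*g\equiv g$ modulo $y_i$ for every $g\in S$. Hence, $\theta$ is the identity modulo $w\fb_{i-1}$. It follows that $\theta$ maps each ideal containing $w\fb_{i-1}$ into itself, and thus onto itself because $S$ is Noetherian. Therefore, $\theta^{-1}(w)$ is a unit multiple of $w$ and
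$$\theta^{-1}(G)\ \equiv\ G\pmod{w\fb_{i-1}}.$$
By Proposition \ref{prop:restrict}, $\theta^{-1}(wG)$ is supported on $\Delta_\pi(W)$. Since $w\fb_{i-1}\subset\fn_{i-1}\fb_{i-1}$, both assertions follow.
\end{proof}

\begin{defn}
\label{defn:U}
Let $\cU\subset R$ be a subset containing $0$ and $1$. Set $\cU^{(0)}=\cU$. Let $\cU^{(d+1)}$ consist of the sums, differences and products of two elements of $\cU^{(d)}$, together with the inverses of those elements of $\cU^{(d)}$ which are units of $R$.
\end{defn}

Observe that $\cU^{(d)}\subset\cU^{(d+1)}$. The following proposition tells us that each passage from $\cU^{(d)}$ to $\cU^{(d+1)}$ costs three dimensions, however large $\cU$ may be.

\begin{prop}
\label{prop:compute}
Let $c=3m+1$, and let $W\subset E_c$ be a hypersurface. Assume that all elementary forms occur in $W$, as do the forms $Y_c-aY_{c-1}$ for $a\in\cU$. Then, for any generic tower, every non-zero element of $\cU^{(m)}$ is supported on $W_{c+1}\subset\Spec R$.
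\end{prop}

\begin{proof}
We say that a form occurs at stage $i$ if it occurs in $W_{c-i}\subset E_i$. Taking $A=Y_i$ in Proposition \ref{prop:eliminate}, we see inductively that all elementary forms in $Y_0,\ldots,Y_i$ occur at stage $i$. Likewise, a form which occurs at stage $i\geq1$ and does not involve $Y_i$ also occurs at stage $i-1$.

Suppose that $i\geq4$ and that $Y_i-aY_{i-1}$ occurs at stage $i$ for every $a\in\cU^{(d)}$. Let $L,L'$ be elementary forms in disjoint subsets of the variables $Y_0,\ldots,Y_{i-2}$. Eliminating $Y_i$ by means of $Y_i-L$, we find that $L-aY_{i-1}$ occurs at stage $i-1$. Eliminating $Y_{i-1}$ by means of $Y_{i-1}-L'$, we then find that $L-aL'$ occurs at stage $i-2$. In particular, the following forms occur at stage $i-2$ for all $a,b\in\cU^{(d)}$:
\begin{gather*}
Y_{i-2}-aY_{i-4},\qquad Y_{i-3}-bY_{i-2},\\
Y_{i-3}\mp Y_{i-2}-bY_{i-4},\qquad Y_{i-4}-aY_{i-3}.
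\end{gather*}
We use the first of these to eliminate $Y_{i-2}$ from the others. At stage $i-3$, we obtain
$$Y_{i-3}-abY_{i-4},\qquad Y_{i-3}-(b\pm a)Y_{i-4},\qquad Y_{i-4}-aY_{i-3}.$$
If $a$ is a unit, the last form is a unit multiple of $Y_{i-3}-a^{-1}Y_{i-4}$. Thus, $Y_{i-3}-aY_{i-4}$ occurs at stage $i-3$ for every $a\in\cU^{(d+1)}$.

After $m$ repetitions, $Y_1-aY_0$ occurs at stage 1 for every $a\in\cU^{(m)}$. If $a\neq0$, we apply Proposition \ref{prop:eliminate} once more with $A=Y_1$. It shows that both $w$ and a series congruent to $a$ modulo $w$ are supported on $W_c\subset E_0$. Proposition \ref{prop:restrict} with $H=\{w=0\}$ completes the proof.
\end{proof}

We shall apply Proposition \ref{prop:compute} to determinants, using the following theorem.

\begin{thm} (S. Berkowitz \cite{Ber}; see also \cite{Cs})
\label{thm:berkowitz}
There is an absolute constant $C$ with the following property. For $M\geq2$, the determinant of a square matrix of size at most $M$ over a commutative ring is obtained from its entries, $0$ and $1$ by at most $C\log^2M$ rounds of simultaneous additions, subtractions and multiplications of pairs of elements.
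\end{thm}

\section{The sections $\iota_\lambda:X_{2m+1}\to X_0$}
\label{sec:iota}

In this section, we construct $2^m$ sections of a composition of $2m+1$ generic projections. Each of these sections transports components of a hypersurface to components of its iterated discriminant. Along a certain subspace of codimension 2, the sections fall into pairs taking values in a common fiber of $\pi_1$.

\begin{notation}
\label{note:X}
Fix $m\geq1$, and set $c=3m+1$ and $n=5m+6$. Let $X_0$ be the smooth germ over $k$ with the $n$ coordinates
$$t,\ x,\ w,\ y_1,\ldots,y_{c-1},\ a_0,b_0,\ a_1,b_1,\ \ldots,\ a_m,b_m,\ z.$$
For each word $\mu$ of length at most $m$ in the letters $0,1$, we define independent linear forms $\alpha_\mu,\beta_\mu$. For the empty word, these are $a_0,b_0$. If $\mu$ has length $j-1$, we set
$$(\alpha_{\mu0},\beta_{\mu0})=(a_j,b_j),\qquad(\alpha_{\mu1},\beta_{\mu1})=(\alpha_\mu-a_j,\ \beta_\mu-b_j).$$
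We reserve the letter $\lambda$ for words of length $m$, and we write $o$ for the word $0\cdots0$ of length $m$. Finally, we choose distinct integers $\gamma_\lambda$ and set $\ell_\lambda=z-\gamma_\lambda x$.
\end{notation}

\begin{prop}
\label{prop:iota}
For any generic tower, there are sections $\iota_\lambda:X_{2m+1}\to X_0$ of $\pi_{2m+1}\cdots\pi_1$ which satisfy $\iota_\lambda^*\ell_\lambda=0$ and have the following properties.
\begin{enumerate}
\item The pull-backs along $\iota_o$ of $t,x,w,y_1,\ldots,y_{c-1},\alpha_o,\alpha_o+\beta_o$ are coordinates on $X_{2m+1}$. We denote them by $t,x,w,y_1,\ldots,y_{c-1},y_c,r$.
\item For each $\lambda$, the series $\iota_\lambda^*\alpha_\lambda$ and $\iota_\lambda^*\beta_\lambda$ generate the ideal $(y_c,r)$.
\item If $\mu$ has length $m-1$, then $\pi_1\iota_{\mu0}$ and $\pi_1\iota_{\mu1}$ agree on $\{y_c=r=0\}$.
\item At the origin, $dr$ is independent of the differential of $\iota_\lambda^*\beta_\lambda$. It is also independent of the differential of $\iota_\lambda^*(\alpha_\lambda-e\beta_\lambda)$ for each $e\in k$ other than $-1$.
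\item If $\lambda\neq\lambda'$, then $\iota_\lambda^*t$ and $\iota_\lambda^*\ell_{\lambda'}$ restrict to coordinates on the plane
$$\Pi\ =\ \{w=y_1=\cdots=y_c=r=0\}\ \subset\ X_{2m+1}.$$
\item Let $W\subset X_0$ be any hypersurface on which all $\ell_\lambda,\alpha_\lambda,\beta_\lambda$ are supported. If $F$ is supported on $W$ and $\iota_\lambda^*F\neq0$, then $\iota_\lambda^*F$ is supported on $W_{2m+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
We first describe the construction for an arbitrary sequence of projections, subject to certain transversality conditions. For each word $\mu$ of length $j$, we shall define a smooth subspace $Z_\mu\subset X_{2(m-j)+1}$ of codimension 2.

We require that $\pi_1$ have a section $\eta_\lambda$ with image $\{\ell_\lambda=0\}$, and we set
$$Z_\lambda\ =\ \{\eta_\lambda^*\alpha_\lambda=\eta_\lambda^*\beta_\lambda=0\}\ \subset\ X_1.$$
Suppose that $Z_{\mu0},Z_{\mu1}\subset X_i$ have been defined. We require that they be transverse to each other, and that $p=\pi_{i+2}\pi_{i+1}$ map each of them isomorphically onto $X_{i+2}$. Let $s_{\mu0}$ be the section of $p$ with image $Z_{\mu1}$, and let $s_{\mu1}$ be the section with image $Z_{\mu0}$. We define
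\begin{equation}
\label{eqn:Z}
Z_\mu\ =\ p(Z_{\mu0}\cap Z_{\mu1})\ =\ s_{\mu0}^{-1}(Z_{\mu0})\ =\ s_{\mu1}^{-1}(Z_{\mu1}).
\end{equation}
Writing $\lambda|j$ for the initial segment of $\lambda$ of length $j$, we set
$$\iota_\lambda\ =\ \eta_\lambda\circ s_{\lambda|m}\circ s_{\lambda|m-1}\circ\cdots\circ s_{\lambda|1}.$$

By (\ref{eqn:Z}), the series $\iota_\lambda^*\alpha_\lambda$ and $\iota_\lambda^*\beta_\lambda$ generate the ideal of $Z_\emptyset$ for every $\lambda$. This gives assertion (2). If $\mu$ has length $m-1$, then $s_{\mu|m-1}\circ\cdots\circ s_{\mu|1}$ maps $Z_\emptyset$ into $Z_\mu$. The sections $s_{\mu0}$ and $s_{\mu1}$ agree on $Z_\mu$, because both are inverse there to the restriction of $p$ to $Z_{\mu0}\cap Z_{\mu1}$. This gives assertion (3).

The tangent spaces of the $Z_\mu$ and the differentials of the sections are obtained by applying the same construction to the linear parts of $\pi_1,\ldots,\pi_{2m+1}$. Thus, our requirements are Zariski open conditions on these linear parts, defined over $k$. So are assertions (1) and (5), and assertion (4) for any given $e$. The entries of the linear parts in a generic tower are algebraically independent over $k$. It therefore suffices to verify these conditions for one sequence of linear projections.

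We take the projections which forget the coordinates of Notation \ref{note:X} one at a time, beginning with $z$. Then $Z_\mu=\{\alpha_\mu=\beta_\mu=0\}$ for every $\mu$. Indeed, for $\mu$ of length $j-1$, the graphs
$$Z_{\mu0}=\{a_j=b_j=0\},\qquad Z_{\mu1}=\{a_j=\alpha_\mu,\ b_j=\beta_\mu\}$$
meet transversely over $\{\alpha_\mu=\beta_\mu=0\}$. Moreover, $\iota_\lambda^*$ fixes $t,x,w,y_1,\ldots,y_{c-1}$, and
$$\iota_\lambda^*\alpha_\lambda=a_0,\qquad\iota_\lambda^*\beta_\lambda=b_0,\qquad\iota_\lambda^*\ell_{\lambda'}=(\gamma_\lambda-\gamma_{\lambda'})x.$$
Hence, $y_c=a_0$ and $r=a_0+b_0$, and assertions (1), (4) and (5) hold for this sequence.

To prove (6), we return to a generic tower. Proposition \ref{prop:restrict} applies to $\eta_\lambda$, so the two equations of $Z_\lambda$ are supported on $W_1$. Suppose inductively that $Z_{\mu0}$ and $Z_{\mu1}$ are each defined by two series supported on $W_i$. Then Corollary \ref{cor:restrict} applies to $s_{\mu0}$ and to $s_{\mu1}$. In view of (\ref{eqn:Z}), it shows that $Z_\mu$ is defined by two series supported on $W_{i+2}$. Thus, Proposition \ref{prop:restrict} or Corollary \ref{cor:restrict} applies to each factor of $\iota_\lambda$. If $\iota_\lambda^*F\neq0$, then the intermediate pull-backs of $F$ are also non-zero, and (6) follows.
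\end{proof}

We emphasize that the sections $\iota_\lambda$ and the plane $\Pi$ depend only upon the tower, and not upon a hypersurface $W$.

\section{Projections of degree $N$}
\label{sec:main}

We now fix an integer $N\geq1$ and combine the constructions of the two preceding sections. Retaining Notation \ref{note:X}, let $\cM$ be the set of monomials of degree at most $N$ in $n$ variables, including $1$. Its cardinality is $M=\binom{n+N}{N}$.

\begin{hypothesis}
\label{hypoth:m}
The integer $m$ satisfies $2^{m-1}>2M$ and $m\geq5+C\log^2M$, where $C$ is the constant of Theorem \ref{thm:berkowitz}.
\end{hypothesis}

Since $\log M\leq N\log(5m+7)$, this hypothesis is satisfied by some $m$ for which
\begin{equation}
\label{eqn:size}
n\ =\ 5m+6\ \leq\ C'N^2\log^2(N+1),
\end{equation}
with $C'$ an absolute constant. We fix such an $m$.

\begin{defn}
\label{defn:VT}
Let $T$ be a polynomial function on $X_0$ with $T(0)=\tau$. For $\kappa\in\cM$, let $\kappa(T)$ denote the value of $\kappa$ on the $n$ coordinates of $X_0$, with $t$ replaced by $T$. We define $V_T\subset X_0$ to be the union of the zero loci of the following polynomials:
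\begin{enumerate}
\item $\ell_\lambda,\ \alpha_\lambda,\ \beta_\lambda$ and $\alpha_\lambda-\kappa(T)\beta_\lambda$, for all $\lambda$ and all $\kappa\in\cM$;
\item $\alpha_o+\beta_o-wy_{c-1}$;
\item $[A]_c$ with $y_c$ replaced by $\alpha_o$, for all elementary forms $A$ in $Y_0,\ldots,Y_c$.
\end{enumerate}
Given a generic tower, we let $R=K[[t,x]]$ be the coordinate ring of the plane $\Pi$, where $K$ is the field of definition of $\pi_1,\ldots,\pi_{2m+1}$. We define a matrix $\Phi(T)$ over $R$ by
$$\Phi(T)_{\mu,\kappa}\ =\ \big(\iota_{\mu0}^*\kappa(T)-\iota_{\mu1}^*\kappa(T)\big)\big|_\Pi.$$
Its rows are indexed by the words $\mu$ of length $m-1$ and its columns by $\cM$.
\end{defn}

The next proposition says that the iterated discriminants of $V_T$ evaluate the minors of $\Phi(T)$.

\begin{prop}
\label{prop:minors}
For any generic tower, there is an identification of $X_{n-2}$ with $\Pi$ under which $x$ and all non-zero minors of $\Phi(T)$ are supported on the plane curve $(V_T)_{n-2}$.
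\end{prop}

\begin{proof}
Fix $\lambda$, and abbreviate $\iota_\lambda^*\kappa(T)$ to $\kappa$. By Proposition \ref{prop:iota}(2), we can write
$$\iota_\lambda^*\alpha_\lambda=py_c+p'r,\qquad\iota_\lambda^*\beta_\lambda=qy_c+q'r,$$
with $d=pq'-p'q$ a unit. The value of $\kappa$ at the origin is $0$ or a power of $\tau$, and so is not $-1$. By Proposition \ref{prop:iota}(4), the series $p$, $q$ and $p-\kappa q$ are units. Set
$$\phi_\alpha=-\frac{p'}{p},\qquad\phi_\beta=-\frac{q'}{q},\qquad\phi_\kappa=-\frac{p'-\kappa q'}{p-\kappa q}\quad(\kappa\in\cM).$$
For each of these series $\phi$, Proposition \ref{prop:iota}(6) shows that $y_c-\phi r$ is supported on $(V_T)_{2m+1}$. The same assertion applied to $\iota_o$ shows that $r-wy_{c-1}$ and the series $[A]_c$, for $A$ elementary, are also supported there.

We use $\pi_{2m+2}$ to identify $X_{2m+2}$ with the smooth component $\{r=wy_{c-1}\}$. This component has coordinates $t,x,w,y_1,\ldots,y_c$, so it is the space $E_c$ of Notation \ref{note:E}. The ideal $\fn_c$ defines $\Pi$ within it. Let $\cU\subset R$ consist of $0$, $1$ and the restrictions to $\Pi$ of all the series $\phi$, for all $\lambda$. By Proposition \ref{prop:restrict}, the elementary forms occur in $(V_T)_{2m+2}$, as do the forms $Y_c-aY_{c-1}$ for $a\in\cU$. Since $(2m+2)+(c+1)=n-2$, Proposition \ref{prop:compute} shows that every non-zero element of $\cU^{(m)}$ is supported on $(V_T)_{n-2}$.

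Direct computation gives
$$\phi_\kappa-\phi_\alpha=\frac{\kappa d}{p(p-\kappa q)},\qquad\phi_\kappa-\phi_\beta=\frac{d}{q(p-\kappa q)}.$$
Using these formulas also for the monomial $1\in\cM$, we recover $\kappa$ as the cross-ratio
$$\kappa\ =\ \frac{(\phi_\kappa-\phi_\alpha)(\phi_1-\phi_\beta)}{(\phi_\kappa-\phi_\beta)(\phi_1-\phi_\alpha)},$$
whose denominator is a unit. Thus, each $\iota_\lambda^*\kappa(T)|_\Pi$ lies in $\cU^{(4)}$. In particular, $x\in\cU^{(4)}$ and the entries of $\Phi(T)$ lie in $\cU^{(5)}$. By Theorem \ref{thm:berkowitz} and Hypothesis \ref{hypoth:m}, the minors of $\Phi(T)$ lie in $\cU^{(m)}$.
\end{proof}

It remains to choose $T$ so that some minor defines a singular curve when $\pi_1$ has degree $N$.

\begin{thm}
\label{thm:main}
For every $N\geq1$, there are an integer $n$ satisfying (\ref{eqn:size}) and germs of algebraic hypersurfaces $V,V^\circ\subset(k^n,0)$ with the following properties.
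\begin{enumerate}
\item The germs $V$ and $V^\circ$ differ by a change of local coordinates.
\item $\dt(V)\ =\ \dt_N(V^\circ)\ =\ n-2$.
\item $\dt_N(V)\ =\ \dt'_N(V)\ =\ n-1$.
\end{enumerate}
In particular, $\dt(V)\neq1+\dt(\Delta_\pi(V))$ for the generic projection $\pi$ of degree $N$.
\end{thm}

\begin{proof}
Set $T^\circ=\tau+t$. Consider the two towers which define $\dt_N$ and $\dt'_N$. For each of them, the row space of $\Phi(T^\circ)$ over the fraction field of $R$ is spanned by at most $M$ rows. Since $2^{m-1}>2M$, there is a word $\mu_*$ whose row lies in the span of the other rows for both towers. We set
$$\lambda_*=\mu_*0,\qquad h=\prod_{\lambda\neq\lambda_*}\ell_\lambda,\qquad T=\tau+t(1+h),$$
and we define $V=V_T$ and $V^\circ=V_{T^\circ}$. These hypersurfaces differ by the change of coordinates $t\mapsto t(1+h)$, which proves (1).

Since $\tau$ is transcendental, there is a derivation $\delta$ of $k$ with $\delta(\tau)=1$. The polynomial $h$ has integer coefficients and does not involve $t$. Thus,
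$$D\ =\ \delta-(1+h)^{-1}\frac{\partial}{\partial t}$$
annihilates $T$ and every coordinate other than $t$. Each equation in Definition \ref{defn:VT} is a polynomial with integer coefficients in these functions, so is annihilated by $D$. Proposition \ref{prop:derivation} gives $\dt(V)\leq n-2$. Using $\delta-\partial/\partial t$ instead, it gives $\dt_N(V^\circ)\leq n-2$. Both inequalities are equalities, because the curves $V_{n-2}$ and $V^\circ_{n-2}$ are non-empty by Proposition \ref{prop:minors}. This proves (2).

To prove (3), we consider either of our two towers. Set
$$\varepsilon\ =\ \iota_{\lambda_*}^*(th)|_\Pi\ \in\ R.$$
By Proposition \ref{prop:iota}(5), $\varepsilon$ is non-zero and its zero locus contains two transverse smooth curves. If $\lambda\neq\lambda_*$, then $\iota_\lambda^*h=0$. Consequently, $\Phi(T)$ and $\Phi(T^\circ)$ agree outside the row $\mu_*$, and
\begin{equation}
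\label{eqn:congruence}
\Phi(T)\ \equiv\ \Phi(T^\circ)\pmod\varepsilon.
\end{equation}

Let $P$ be the first component of $\pi_1$. Because $P$ is a polynomial of degree $N$, we can write $P=\sum_{\kappa\in\cM}P_\kappa\,\kappa(T^\circ)$ with $P_\kappa\in K$. By Proposition \ref{prop:iota}(3), every row of $\Phi(T^\circ)$ annihilates the vector $(P_\kappa)$. On the other hand, the product of this vector with the row $\mu_*$ of $\Phi(T)$ is
$$\iota_{\lambda_*}^*\big(P(t+th,x,\ldots,z)-P(t,x,\ldots,z)\big)\big|_\Pi.$$
This is a unit multiple of $\varepsilon$, because the coefficient of $t$ in $P$ is non-zero. Hence, the row $\mu_*$ of $\Phi(T)$ does not lie in the span of the other rows.

Let $\rho$ be the rank of $\Phi(T^\circ)$. By the choice of $\mu_*$, the matrix $\Phi(T)$ has rank $\rho+1$, and so has a non-zero minor of size $\rho+1$. The corresponding minor of $\Phi(T^\circ)$ vanishes. By (\ref{eqn:congruence}), our non-zero minor is therefore divisible by $\varepsilon$. Proposition \ref{prop:minors} now shows that $\varepsilon$ is supported on $V_{n-2}$. Thus, this plane curve is singular, $V_{n-1}$ is non-empty, and (3) follows.
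\end{proof}

\begin{cor}
\label{cor:growth}
There is an absolute constant $C''>0$ with the following property. Let $\sigma\geq2$, and suppose that $\dt_N(W)=\dt(W)$ for every algebraic hypersurface germ $W$ over $k$ with $\dt(W)\leq\sigma$. Then
$$N\ \geq\ C''\,\frac{\sqrt\sigma}{\log\sigma}.$$
The same statement holds with $\dt'_N$ in place of $\dt_N$.
\end{cor}

\begin{proof}
The hypersurface $V$ of Theorem \ref{thm:main} must satisfy $\dt(V)>\sigma$. Hence, $\sigma<C'N^2\log^2(N+1)$ by (\ref{eqn:size}). If $N<\sigma$, then $\log(N+1)\leq\log\sigma$ and the inequality follows. If $N\geq\sigma$, the inequality is clear.
\end{proof}

\begin{remark}
\label{remark:complex}
Theorem \ref{thm:main} can be restated for $k=\bC$ without indeterminates. The hypersurface $V$ is defined over $\bQ(\tau)$, and Definition \ref{defn:dt} is unaffected by extension of scalars. Thus, $\dt(V)\neq1+\dt(\Delta_\pi(V))$ for every complex polynomial projection $\pi$ of degree $N$ whose coefficients are algebraically independent over $\bQ(\tau)$. Such projections are Zariski dense among projections of degree at most $N$. Consequently, no non-empty Zariski open condition on the $N$-jet of $\pi$ guarantees that $\dt(V)=1+\dt(\Delta_\pi(V))$.
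\end{remark}

In our examples, projections of degree $N$ overestimate the dimensionality type. Our method does not decide whether they can err in the other direction. For $N=1$, this is closely related to the question in \cite[\S2.1]{PP} of whether generic linear Zariski equisingularity implies generic Zariski equisingularity.

\begin{question}
\label{ques:under}
Is $\dt(W)\leq\dt_N(W)$ for every hypersurface $W$ and every $N\geq1$?
\end{question}

\end{document}
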